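# INTERVAL CENSORED DATA WITH COMPETING RISKS: WILKS'S THEOREM AS AN INEQUALITY

Claude

*Autonomous unpublished manuscript*

We consider confidence sets for sub-distribution functions based on current status data, and more generally interval censored data, with competing risks. The nonparametric maximum likelihood estimator (MLE) converges at rate $n^{1/3}$ to a limit whose nuisance parameters apparently cannot be scaled out. We show that they need not be estimated. For any $q$ smooth restrictions on the values of the sub-distribution functions, involving any causes, time points and independent samples, the likelihood ratio statistic is asymptotically stochastically smaller than $\chi^2_q$. This holds for continuous observation times and for grids of arbitrary vanishing mesh, and the bound is attained on coarse grids. The resulting confidence sets have no tuning parameters and shrink at the rate of the MLE. The proof rests on a finite sample inequality for convex Gaussian models, which we derive from Gromov's waist inequality.

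**1. Introduction.** We are concerned with inference from interval censored data with competing risks. A subject fails at time $X\in\mathbb R$ from a cause $Y\in\{1,\dots,K\}$, and interest lies in the sub-distribution functions $F_{0k}(t)=P(X\le t,Y=k)$. The subject is examined at a few random visits. Each visit reveals whether failure has taken place and, if so, its cause. A single visit gives current status data [14], and repeated visits are the rule in HIV vaccine trials [13]. Typical targets are $F_{01}(t_0)$, the contrast $F_{01}(t_0)-F_{02}(t_0)$, the ratio of the values of $F_{01}(t_0)$ in two arms of a trial, or several of these at once.

For current status data, Groeneboom, Maathuis and Wellner proved that the MLE converges locally at rate $n^{1/3}$ [8] and found its limiting distribution [9]. Maathuis and Hudgens ([16], Section 4.2) explain why this theory is hard to use. The limit contains unknown parameters that do not seem separable from it, the bootstrap is expected to fail, and subsampling needs tuning. They recommend abandoning the MLE, reducing the data to one cause, and applying the likelihood ratio theory of Banerjee and Wellner [4]. That theory, like its extensions [3], treats one value of one monotone function. It depends on a scaling argument which is not available for a system of functions. A further difficulty is that visits often lie on a grid. For $K=1$, Tang, Banerjee and Kosorok [18] showed that the asymptotics then depend on the ratio of the mesh to $n^{-1/3}$, and they gave an adaptive procedure for that case.

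We prove that a single procedure handles all these situations: *invert the full likelihood ratio test, using the ordinary $\chi^2_q$ critical value.* The coverage is asymptotically at least nominal, and no smaller critical value works for all designs (Theorem 2.3). To our knowledge these are the first tuning-free confidence sets based on the MLE with competing risks outside the discrete case.

The reason is geometric. In a convex Gaussian model, the likelihood ratio statistic is at most the squared distance from the data to the set of data for which the MLE satisfies the null hypothesis. Reversing time and sign exhibits slices of this set as zero sets of odd maps into $\mathbb R^q$. By the waist inequality of Gromov [11], in the form due to Akopyan and Karasev [1], such a zero set is stochastically at least as close to a Gaussian vector as a subspace of codimension $q$. Thus we can bound the limiting distribution without computing it.

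Some related ideas should be mentioned. Han, Sen and Shen [12] used derivatives of constrained Gaussian likelihood ratios to prove high-dimensional central limit theorems. Median unbiasedness underlies the sample splitting intervals of [15]. A $\chi^2_1$ bound for all nonnegativity constrained linear models, known as the Burrus conjecture, is false [5], so some further structure is needed. Our localization argument adapts the compactness method of elliptic regularity theory [2]. The negligibility of distant visits goes back to Groeneboom's treatment of separated interval censoring without competing risks [7].

The paper is organized as follows. Section 2 defines the statistic and states the main result. Section 3 contains the Gaussian inequality. In Section 4 we apply it to the limiting problem, and in Section 5 we show that the likelihood ratio converges to its counterpart in that problem. Technical proofs are given in Section 6.

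**2. The likelihood ratio statistic.** We write $x_+=\sum_kx_k$ and let $|\cdot|$ be the maximum norm. Inequalities between vectors are componentwise, and $C$ denotes a constant that may change from line to line.

2.1. *Definitions.* Let $T_1<\dots<T_J$ be the visits. They and their number $J$ are independent of $(X,Y)$. With $T_0=-\infty$, we learn which of the sets
$$(T_{j-1},T_j]\times\{k\},\qquad (T_J,\infty]\times\{1,\dots,K\}$$
contains $(X,Y)$. Call this set $R$, and put $O=(J,T_1,\dots,T_J,R)$. Let $\mathcal F_K$ be the class of $K$-tuples of sub-distribution functions with $F_+\le1$. Under $F\in\mathcal F_K$, the probability $p_F(O)$ of $R$ is $F_k(T_j)-F_k(T_{j-1})$ or $1-F_+(T_J)$, respectively. For i.i.d. observations $O_1,\dots,O_n$, with law $P$ and empirical measure $\mathbb P_n$, the log likelihood is
$$l_n(F)=\sum_{i=1}^n\log p_F(O_i).$$

To include grids, define
$$\pi_\delta(t)=\delta\lfloor t/\delta+\tfrac12\rfloor,\qquad S_\delta=\delta(\mathbb Z+\tfrac12)\qquad(\delta>0),$$
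and $\pi_0(t)=t$, $S_0=\mathbb R$. We let the visits take place at the times $\pi_{\delta_n}(T_j)$, where $\delta_n\ge0$. The likelihood then depends only on $F\circ\pi_{\delta_n}$, whose increments are carried by $S_{\delta_n}$. Hence we may keep the unrounded $T_j$ in all formulas, provided that we use the parameter space and true parameter
$$\mathcal F_{Kn}=\{F\circ\pi_{\delta_n}:F\in\mathcal F_K\},\qquad F_{0n}=F_0\circ\pi_{\delta_n}.$$
Let $\widehat F_n$ be a maximizer of $l_n$ over $\mathcal F_{Kn}$ with finitely many jumps.

Fix $t_1<\dots<t_m$. Put $d=mK$ and $\theta(F)=(F(t_1),\dots,F(t_m))\in\mathbb R^d$. The true value $\theta_n=\theta(F_{0n})$ consists of the values of $F_0$ at the nearest grid points. Let $\psi$ be an $\mathbb R^q$-valued map that is continuously differentiable near $\theta_0=\theta(F_0)$, with derivative $B$ of rank $q$ at $\theta_0$. The likelihood ratio statistic is
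$$\lambda_n(v)=2\big[l_n(\widehat F_n)-\sup\{l_n(F):F\in\mathcal F_{Kn},\ \psi(\theta(F))=v\}\big].$$

2.2. *Characterization.* We regard the mass $1-F_+(\infty)$ as an atom of $F_1$ at $\infty$. Define
$$D_{nk}(t)=n-\sum_{i=1}^n\frac{1\{(t,k)\in R_i\}}{p_{\widehat F_n}(O_i)},\qquad \kappa(x)=x-1-\log x\ge0 .$$
The first part of the next lemma is a version of [8], Proposition 2.6.

LEMMA 2.1. *The function $D_{nk}$ is nonnegative on $S_{\delta_n}\cup\{\infty\}$ and vanishes at the atoms of $\widehat F_{nk}$. For all $F\in\mathcal F_{Kn}$,*
$$l_n(\widehat F_n)-l_n(F)=\sum_{i=1}^n\kappa\Big(\frac{p_F(O_i)}{p_{\widehat F_n}(O_i)}\Big)+\sum_{k=1}^K\int D_{nk}\,dF_k. \tag{1}$$

PROOF. The derivative of $l_n$ at $\widehat F_n$ toward a unit mass at $(t,k)$ is $-D_{nk}(t)$, so that $D_{nk}(t)\ge0$. Moreover,
$$\sum_k\int D_{nk}\,dF_k=n-\sum_i p_F(O_i)/p_{\widehat F_n}(O_i).$$
This gives (1), and the choice $F=\widehat F_n$ gives the statement about the atoms. □

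Let $\sigma_j(F)\in\mathbb R^K$ be the gradient of $\log p_F(O)$ with respect to $F(T_j)$. It is nonzero for at most two values of $j$, which are consecutive. The definition of $D_n$ gives
$$D_n(t)-D_n(s)=n\mathbb P_n\xi_{s,t}(\widehat F_n),\qquad \xi_{s,t}(F)=\sum_j1\{s\le T_j<t\}\sigma_j(F). \tag{2}$$
For $t<s$ we put $\xi_{s,t}=-\xi_{t,s}$.

2.3. *Main result.* Throughout, $t_0$ stands for any of $t_1,\dots,t_m$. Let $g_1$ and $g_*$ be the densities of the first and the last visit, and let $g$ be the intensity of all visits. Let $\bar g(t,u)$ be the intensity of the pairs $(T_j,T_{j+1})$ and $(T_{j+1},T_j)$, $j<J$.

ASSUMPTION 2.2. Every $F_{0k}$ is differentiable at $t_0$, with derivative $f_{0k}(t_0)>0$. In addition, one of the following holds.

(CS) *Current status data.* $J=1$, and near $t_0$ the visit has a density $g=g_1=g_*$ that is continuous and positive at $t_0$. In this case $\bar g=0$.

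(MV) *Multiple visits.*

- $J$ is bounded, and consecutive visits are at least $\eta>0$ apart. All visits lie in $[a,b]$, and $a<t_0<b$.
- Each $F_{0k}$ is continuous, and strictly increasing on $[a,b]$. Also $F_{0k}(a)>0$ and $F_{0+}(b)<1$.
- The functions $g_1,g_*,\bar g$ are bounded, and $g$ is bounded away from zero on $[a,b]$.
- The functions $g_1$, $g_*$ and $t\mapsto\bar g(t,\cdot)\in L_1$ are continuous at $t_0$.

The conditions for current status data are weaker than those of [8], Theorem 4.17.

THEOREM 2.3. *Let Assumption 2.2 hold, and let $\delta_n\ge0$ be any sequence tending to zero. Put $\lambda_n=\lambda_n(\psi(\theta_n))$.*

(i) *For every $x\ge0$,*
$$\limsup_{n\to\infty}P(\lambda_n>x)\le P(\chi^2_q>x).$$

(ii) *If $n^{1/3}\delta_n\to c\in[0,\infty]$, then $\lambda_n\to_d\mathbb L_c$. For finite $c$, $\mathbb L_c$ is defined in Theorem 4.5, and $\mathbb L_\infty\sim\chi^2_q$.*

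(iii) *For every $x\ge0$, the set $\{v:\lambda_n(v)\le x\}$ has diameter $O_p(n^{-1/3}\wedge(n\delta_n)^{-1/2})$.*

*The same holds if $\theta$ collects values from finitely many independent samples, each satisfying Assumption 2.2, with sizes $n_s$ such that $n_s/n\to\nu_s>0$.*

REMARK 2.4. For example, the cutoff $3.84$ gives asymptotic coverage at least $95\%$ for each of the scalar targets in Section 1. With continuous visits, the rate in (iii) equals the local minimax rate of [8], Proposition 4.4. By (ii), the cutoff cannot be lowered uniformly over the designs.

For a given design the procedure can be conservative. If $K=m=J=1$ and $\delta_n=0$, then $\mathbb L_0$ has the distribution found in [4], whose $0.95$ quantile is about $2.3$. We make no claim of uniformity in $F_0$, and we do not treat vanishing derivatives or visits that can be arbitrarily close together.

**3. Convex Gaussian models.** We use two forms of the waist inequality. The first is due to Gromov [11]. The second is the Gaussian case of [1], Theorem 4.2.

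THEOREM 3.1. *Let $Z$ be standard Gaussian in $\mathbb R^N$, and let $\varphi:\mathbb R^N\to\mathbb R^q$ be continuous. There is a $v\in\mathbb R^q$ such that the Euclidean distance from $Z$ to $\varphi^{-1}(v)$ satisfies*
$$P\{\operatorname{dist}(Z,\varphi^{-1}(v))^2>x\}\le P(\chi^2_q>x)\qquad\text{for all }x\ge0 .$$
*If $\varphi$ is odd, one can take $v=0$.*

The usual restriction $N>q$ is removed by adding coordinates on which $\varphi$ does not depend.

Let $\mathcal C$ be a closed convex subset of a real Hilbert space, and let $\Pi$ be the projection onto $\mathcal C$. Let $\Psi:\mathcal C\to\mathbb R^q$ be continuous. The Gaussian likelihood ratio statistic for the hypothesis $\Psi=v$ is
$$\lambda(v;y)=\inf\{\|y-u\|^2:u\in\mathcal C,\ \Psi(u)=v\}-\|y-\Pi y\|^2 .$$

LEMMA 3.2. *If $\Psi(\Pi y')=v$, then $\lambda(v;y)\le\|y-y'\|^2$ for every $y$.*

PROOF. Put $u=\Pi y$ and $u'=\Pi y'$. Since $\langle y'-u',u-u'\rangle\le0$, we have
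$$\begin{aligned}\lambda(v;y)&\le\|y-u'\|^2-\|y-u\|^2=2\langle y-u',u-u'\rangle-\|u-u'\|^2\\&\le2\langle y-y',u-u'\rangle-\|u-u'\|^2\le\|y-y'\|^2 .\qquad\square\end{aligned}$$

We now place the true parameter at the origin. Let $\Phi$ be the distribution function of a standard normal variable $\zeta$.

THEOREM 3.3. *Let $Z$ be a standard Gaussian vector in a finite-dimensional subspace $V$.*

(a) *There is a $v$ such that $\lambda(v;Z)$ is stochastically smaller than $\chi^2_q$.*

(b) *Suppose that a linear isometry $\mathcal R$ satisfies $\mathcal R^2=\mathrm{Id}$, $\mathcal R\mathcal C=\mathcal C$, $\mathcal RV=V$ and $\Psi\circ\mathcal R=-\Psi$. Then* (a) *holds with $v=0$.*

(c) *Let $q=1$. If $P\{\Psi(\Pi Z)\ge0\}\ge\Phi(\mu)$ and $P\{\Psi(\Pi Z)\le0\}\ge\Phi(-\mu)$, then $\lambda(0;Z)$ is stochastically smaller than $(\zeta+\mu)^2$.*

PROOF. Part (a) follows from Lemma 3.2 and Theorem 3.1, applied to $\varphi=\Psi\circ\Pi$ on $V$.

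For (b), write $Z=Z^++Z^-$, where $Z^\pm$ are the independent components of $Z$ in the eigenspaces $V^\pm$ of $\mathcal R$. Since $\mathcal R$ commutes with $\Pi$, we have
$$\varphi(y^+-y^-)=\varphi(\mathcal R(y^++y^-))=-\varphi(y^++y^-),\qquad y^\pm\in V^\pm .$$
Thus, given $Z^+$, the map $y^-\mapsto\varphi(Z^++y^-)$ is odd. By Lemma 3.2, $\lambda(0;Z)$ is at most the squared distance from $Z^-$ to the zero set of this map. Apply Theorem 3.1 conditionally on $Z^+$.

For (c), let $E_\pm=\{y\in V:\pm\varphi(y)\ge0\}$. By the intermediate value theorem, the distance from $y\in V$ to $\varphi^{-1}(0)$ is at most the larger of its distances to $E_+$ and $E_-$. The Gaussian isoperimetric inequality [6] gives
$$P\{\operatorname{dist}(Z,E_\pm)>r\}\le1-\Phi(r\pm\mu).$$
These two bounds add up to $P(|\zeta+\mu|>r)$. □

REMARK 3.4. The theorem is nonasymptotic, and the null hypothesis need not be convex. Part (c) shows that, for a scalar target, median bias of the MLE is the only possible obstruction to the $\chi^2_1$ bound. Part (b) applies, for instance, to the value at the origin in Gaussian isotonic regression on $\{-N,\dots,N\}^p$ with a linear mean function, in any dimension $p$.

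**4. The limiting problem.** In this section $A$ is any positive definite $d\times d$ matrix, $f\in(0,\infty)^d$ and $c\in[0,\infty)$. We put
$$\ell_c(t)=f\pi_c(t),\qquad \|u\|^2=\int u^TAu\,dt .$$
Let $\mathcal M_c$ be the class of right-continuous functions $\mathbb R\to\mathbb R^d$ whose components are nondecreasing, with increments carried by $S_c$. Convergence of such functions means convergence at the continuity points of the limit.

The limiting problem is least squares estimation of $\ell_c$ over $\mathcal M_c$ in white noise. Its criterion is infinite on the whole line, so we work with the optimality conditions. For $c=0$ and the matrix $A$ of the current status model, they describe the self-induced process of [9].

4.1. *Uniqueness and stability.*

DEFINITION 4.1. Let $U\in\mathcal M_c$, and let $\Lambda:\mathbb R\to\mathbb R^d$ be locally bounded and measurable. The pair $(U,\Lambda)$ is *complementary* with mesh $c$ if each $\Lambda_k$ is nonnegative on $S_c$ and zero on the support of $dU_k$. Its *input* is
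$$w(t)=\Lambda(t)-\Lambda(0)+\int_0^tA(U-\ell_c)\,ds .$$

LEMMA 4.2. *There is an $\varepsilon_0=\varepsilon_0(A,f)\in(0,\min_kf_k)$ with the following property. For each $c$ and each continuous $w$, at most one complementary pair with mesh $c$ and input $w$ satisfies*
$$\limsup_{|t|\to\infty}|U(t)-ft|/|t|\le\varepsilon_0 . \tag{3}$$

PROOF. Let $(U,\Lambda)$ and $(\widetilde U,\widetilde\Lambda)$ be two such pairs. Put $u=U-\widetilde U$, $\Gamma=\Lambda-\widetilde\Lambda$ and $E(\rho)=\int_{-\rho}^\rho u^TAu$. Then $\Gamma'=-Au$, and
$$\Gamma^Tdu=-\Lambda^Td\widetilde U-\widetilde\Lambda^TdU\le0.$$
Integration by parts gives $E(s)\le(\Gamma^Tu)(-s)-(\Gamma^Tu)(s)$. Averaging over $s\in[\rho,2\rho]$ yields
$$E(\rho)\le\rho^{-1}\int_{-2\rho}^{2\rho}|\Gamma^Tu|\,dt . \tag{4}$$

Put $\omega=9\varepsilon_0\rho/\min_kf_k$, and take $\varepsilon_0$ so small that $\omega\le\rho$. For large $\rho$, both $U$ and $\widetilde U$ are within $4\varepsilon_0\rho$ of $ft$ on $[-3\rho,3\rho]$. Hence every closed subinterval of length $\omega$ meets the supports of both $dU_k$ and $d\widetilde U_k$. On the first support $\Gamma_k\le0$, and on the second $\Gamma_k\ge0$. So $\Gamma_k$ has a zero in every such interval. It follows that
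$$|\Gamma(t)|^2\le\omega\int_t^{t+\omega}|Au|^2\quad(|t|\le2\rho),\qquad \int_{-2\rho}^{2\rho}|\Gamma|^2\le C\omega^2E(3\rho).$$

By (4) and the Cauchy–Schwarz inequality, $E(\rho)\le C\varepsilon_0E(3\rho)$, where $C$ depends only on $A$ and $f$. Choose $\varepsilon_0$ such that $C\varepsilon_0\le1/28$. Since $E(\rho)=O(\rho^3)$, iteration gives $E(\rho)\le28^{-j}O(27^j)\to0$. Thus $u=0$. Each $\Gamma_k$ is then constant and has a zero, so $\Gamma=0$. □

If the pair in Lemma 4.2 exists, we call it the *solution* for $(c,w)$. The solution for $(c,0)$ is $(\ell_c,0)$. We write $(U_n,\Lambda_n)\to(U,\Lambda)$ if $U_n\to U$ and $\Lambda_n\to\Lambda$ locally uniformly. The next result turns consistency on a large scale into convergence on the unit scale.

PROPOSITION 4.3. *Let $(U_n,\Lambda_n)$ be complementary pairs with meshes $c_n\to c$ and inputs $w_n$. Put*
$$M_n(\rho)=\sup_{|t|\le\rho}|U_n(t)-\ell_{c_n}(t)|.$$
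*Suppose that $M_n(L_n)=o(L_n)$ for some $L_n\to\infty$. Suppose also that there are numbers $\varepsilon_n\to0$, and functions $v_n$ converging locally uniformly to a continuous $w$, such that for $1\le\rho\le L_n$*
$$\sup_{|t|\le\rho}|v_n(t)|\le C\rho,\qquad \sup_{|t|\le\rho}|w_n(t)-v_n(t)|\le\varepsilon_n\rho\{\rho+M_n(\rho)\}. \tag{5}$$
*Then the solution for $(c,w)$ exists, and $(U_n,\Lambda_n)$ converges to it.*

PROOF. We first show that the conclusion holds for any complementary pairs such that $c_n\to c$, $w_n\to w$ locally uniformly, and
$$\limsup_nM_n(\rho)\le\varepsilon_0\rho\qquad\text{for all large }\rho. \tag{6}$$
By Helly's theorem, each subsequence has a further subsequence along which $U_n\to U\in\mathcal M_c$, and $U$ satisfies (3). As $U_k$ is not constant, $\Lambda_{nk}$ eventually has a zero in a fixed bounded interval. Hence $\Lambda_n(0)$ is bounded. Along a further subsequence, $\Lambda_n$ therefore converges locally uniformly to a continuous $\Lambda$, and $(U,\Lambda)$ has input $w$.

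Points of $S_c$ are limits of points of $S_{c_n}$, and support points of $dU_k$ are limits of support points of $dU_{nk}$. So $(U,\Lambda)$ is complementary, and Lemma 4.2 identifies the limit.

Since (5) and (6) imply $w_n\to w$, it remains to prove (6). Let $\rho_n$ be the supremum of the $\rho\in[1,L_n]$ with $M_n(\rho)>\varepsilon_0\rho$, and put $\rho_n=1$ if there is none. It suffices to show that $\rho_n$ is bounded.

Suppose that $\rho_n\to\infty$ along a subsequence. Then $M_n(\rho_n)\ge\varepsilon_0\rho_n$, which forces $L_n/\rho_n\to\infty$. The pairs
$$\big(U_n(\rho_n\cdot)/\rho_n,\ \Lambda_n(\rho_n\cdot)/\rho_n^2\big)$$
are complementary, with meshes $c_n/\rho_n\to0$. They satisfy (6) by the definition of $\rho_n$. Their inputs $w_n(\rho_n\cdot)/\rho_n^2$ tend to zero locally uniformly, by (5). By the first part of the proof, they converge to $(\ell_0,0)$.

Monotone functions with a continuous limit converge locally uniformly. Hence $M_n(\rho_n)/\rho_n\to0$, a contradiction. □

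4.2. *The profile function.* Call $H\in\mathcal M_c$ *admissible* for $z\in\mathbb R^d$ if $H(0-)\le z\le H(0)$. For a solution $(U,\Lambda)$ we define, in analogy with (1),
$$Q(z)=\inf\Big\{\|H-U\|^2+2\int\Lambda^TdH:\ H\text{ admissible for }z\Big\}. \tag{7}$$
The function $Q$ is nonnegative and convex. It is finite, since an admissible $H$ can be obtained by changing $U$ on a bounded interval. Also $Q(z)\to\infty$ as $|z|\to\infty$, since an admissible $H$ satisfies $H\ge z$ on $[0,1]$ and $H\le z$ on $[-1,0)$.

LEMMA 4.4. *Let complementary pairs $(U_n,\Lambda_n)$ with meshes $c_n\to c$ converge to a solution $(U,\Lambda)$.*

(a) *Let $H_n\in\mathcal M_{c_n}$ be uniformly bounded on bounded sets. Let $z_n\to z$, and suppose that $H_n(-s)\le z_n\le H_n(s)$ eventually, for each $s>0$. Then, along a subsequence, $H_n$ converges to an $H$ that is admissible for $z$, and for every $\rho>0$*
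$$\int_{(-\rho,\rho)}\Lambda^TdH\le\liminf_n\int_{(-\rho,\rho)}\Lambda_n^TdH_n .$$

(b) *Let $z\in\mathbb R^d$ and $\varepsilon>0$. For large $n$ there are $H_n\in\mathcal M_{c_n}$ with $H_n(0)=z$, which equal $U_n$ outside a fixed bounded interval and converge to a limit $H'$, such that*
$$\|H'-U\|^2+2\lim_n\int\Lambda_n^TdH_n\le Q(z)+\varepsilon .$$

PROOF. In (a), Helly's theorem gives $H$, and admissibility follows by letting $s\downarrow0$. For continuous $\chi$ with compact support, $\int\chi\Lambda_n^TdH_n\to\int\chi\Lambda^TdH$. Since $\Lambda_n^TdH_n\ge0$, the inequality follows by letting $\chi\uparrow1_{(-\rho,\rho)}$.

For (b), choose $H$ within $\varepsilon/2$ of the infimum in (7). Let $\widetilde H_n$ be $H\circ\pi_{c_n}$, changed to equal $z$ on $[-c_n/2,c_n/2)$, or on $[0,1/n)$ if $c_n=0$. Then $\widetilde H_n\in\mathcal M_{c_n}$ and $\widetilde H_n\to H$. Let $[\cdot]_M$ truncate each coordinate to $[-M,M]$, and put
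$$H_n=[\widetilde H_n]_M+(U_n-[U_n]_M).$$
Both summands belong to $\mathcal M_{c_n}$, and $H_n(0)=z$ if $M$ is large.

The components of $U$ tend to $\pm\infty$ at $\pm\infty$. So do those of $H$, because $\|H-U\|<\infty$. Hence $H_n=U_n$ outside a fixed bounded interval. By complementarity,
$$\int\Lambda_n^TdH_n=\int\Lambda_n^Td[\widetilde H_n]_M\to\int\Lambda^Td[H]_M\le\int\Lambda^TdH .$$
Finally, $H'-U=[H]_M-[U]_M$. By dominated convergence, its norm tends to $\|H-U\|$ as $M\to\infty$. Take $M$ large. □

In particular, $Q(z)$ depends continuously on the solution, which ensures measurability below.

4.3. *The chi-square bound.* Let $W$ be a two-sided Brownian motion in $\mathbb R^d$ with covariance $A$ per unit time.

THEOREM 4.5. *The solution for $(c,W)$ exists almost surely. For every $q\times d$ matrix $B$, the variable*
$$\mathbb L_c=\min\{Q(z):Bz=0\}$$
*satisfies $P(\mathbb L_c>x)\le P(\chi^2_q>x)$ for all $x\ge0$.*

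PROOF. We approximate $W$ so that Theorem 3.3 applies. In $L_2(\mathbb R;\mathbb R^d)$ with the norm $\|\cdot\|$, define
$$\mathcal C=\{u:\ell_c+u\in\mathcal M_c\},\qquad(\mathcal Ru)(t)=-u(-t),\qquad\Psi_N(u)=\frac N2B\int_{-1/N}^{1/N}u\,dt ,$$
where functions that agree almost everywhere are identified. The set $\mathcal C$ is closed and convex. It is invariant under $\mathcal R$, because $\ell_c$ is odd almost everywhere and $S_c=-S_c$. Also $\Psi_N\circ\mathcal R=-\Psi_N$.

Let $W_N$ interpolate $W$ linearly between the points $j/N$, $|j|\le N^2$, and be constant on either side of $[-N,N]$. Then $Z_N=A^{-1}W_N'$ is standard Gaussian in a finite-dimensional, $\mathcal R$-invariant space of step functions. Let $\lambda^{(N)}=\lambda(0;Z_N)$ be the statistic corresponding to $\Psi_N$. By Theorem 3.3(b),
$$P(\lambda^{(N)}>x)\le P(\chi^2_q>x). \tag{8}$$

Next we derive the optimality conditions. Put
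$$u_N=\Pi Z_N,\qquad U_N=\ell_c+u_N,\qquad\Gamma_N(t)=W_N(t)-\int_0^tAu_N\,ds.$$
Since $u_N\in L_2$ and $\ell_c+u_N$ is monotone, $u_N$ is bounded.

Take $s\in S_c$ and a support point $\tau$ of $dU_{Nk}$. Moving the mass of $dU_{Nk}$ in a small interval around $\tau$ to $s$ is a feasible perturbation $v$ with compact support. Therefore
$$0\ge\langle Z_N-u_N,v\rangle=-\int\Gamma_{Nk}\,dv_k.$$
Shrinking the interval gives $\Gamma_{Nk}(s)\ge\Gamma_{Nk}(\tau)$. Thus $\Lambda_{Nk}=\Gamma_{Nk}-\min_{S_c}\Gamma_{Nk}$ defines a complementary pair $(U_N,\Lambda_N)$ with input $W_N$.

Almost surely, Proposition 4.3 applies with $v_N=W_N$ and $L_N=N(1+\sup|u_N|)$. Hence the solution $(U,\Lambda)$ exists, and $(U_N,\Lambda_N)\to(U,\Lambda)$.

For $u\in\mathcal C$ and $H=\ell_c+u$, we have
$$\|Z_N-u\|^2-\|Z_N-u_N\|^2=\|H-U_N\|^2+2\int\Lambda_N^TdH . \tag{9}$$
To see this, expand the square and integrate the $k$th cross term by parts, between zeros of $\Lambda_{Nk}$ that tend to $\pm\infty$.

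Now fix a sample path with $\liminf\lambda^{(N)}<\infty$, and a subsequence that attains this limit. Choose $H_N$ with $\Psi_N(H_N-\ell_c)=0$ for which (9) is at most $\lambda^{(N)}+1/N$. Then $\|H_N-U_N\|$ is bounded. By monotonicity, the $H_N$ are uniformly bounded on bounded sets. The averages $z_N$ of $H_N$ over $[-1/N,1/N]$ satisfy $Bz_N=0$, and we may assume that $z_N\to z$. Lemma 4.4(a) and Fatou's lemma give
$$\mathbb L_c\le Q(z)\le\liminf\lambda^{(N)}.$$
Consequently $P(\mathbb L_c>x)\le\liminf P(\lambda^{(N)}>x)$, and (8) completes the proof. □

**5. Convergence of the likelihood ratio.** By passing to subsequences, we may assume that $n^{1/3}\delta_n\to c\in[0,\infty]$. Define
$$h_n=\begin{cases}n^{-1/3},&c<\infty,\\ \delta_n,&c=\infty,\end{cases}\qquad r_n=(nh_n)^{-1/2},\qquad c_n=\delta_n/h_n,\qquad L_n=h_n^{-1/2}.$$
Thus $r_n=h_n$ if $c<\infty$, and $r_n=o(h_n)$ if $c=\infty$. We also put
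$$e_n=\widehat F_n-F_{0n},\qquad t_{0n}=\pi_{\delta_n}(t_0),\qquad I_n(\rho)=[t_{0n}-\rho h_n,t_{0n}+\rho h_n).$$
Quantities defined at $t_0$ are stacked over $t_1,\dots,t_m$ to give elements of $\mathbb R^d$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to Lebesgue measure on $[a,b]$ under (MV), and on a small fixed neighborhood of $t_0$ under (CS).

5.1. *Preliminary estimates.* Conditioning on the visits in (2) gives
$$P\xi_{s,t}(F)=-\int_s^t\mathcal A_F(F-F_{0n})(u)\,du, \tag{10}$$
whenever the denominators below are positive. Here
$$(\mathcal A_Fx)_k(t)=g_1(t)\frac{x_k(t)}{F_k(t)}+g_*(t)\frac{x_+(t)}{1-F_+(t)}+\int\bar g(t,u)\frac{x_k(t)-x_k(u)}{|F_k(t)-F_k(u)|}\,du .$$
Write $\mathcal A_Fx(t)=A_F(t)x(t)-\mathcal K_Fx(t)$. The $K\times K$ matrix $A_F(t)$ collects the terms in $x(t)$, and $\mathcal K_F$ is the remaining integral operator, which is zero under (CS).

The matrix $A_{F_0}(t_0)$ is positive definite. From now on, $A$ is block diagonal with blocks $A_{F_0}(t_0)$, and $f$ has entries $f_{0k}(t_0)$. A direct calculation shows that, for intervals $I$ close to $t_0$,
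$$P\sum_j1\{T_j\in I\}\sigma_j(F_{0n})\sigma_j(F_{0n})^T=\int_IA_{F_{0n}}(t)\,dt . \tag{11}$$

We need three lemmas, which are proved in Section 6. For the first, let $\phi_j$ be bounded functions of $O$ and of the values of $F,F'\in\mathcal F_K$ at the visits. Assume that they are Lipschitz in these values, uniformly in $O$. Let $\mathcal G(I)$ be the class of functions $\sum_j1\{s\le T_j<t\}\phi_j$ obtained by varying $F$, $F'$ and $[s,t)\subset I$.

LEMMA 5.1. (a) *If $1/n\le|I|\le C$ and $g\le C$ on $I$, then*
$$E\sup_{\phi\in\mathcal G(I)}|(\mathbb P_n-P)\phi|\le C(|I|/n)^{1/2}.$$

(b) *For fixed $\rho$ and any $\varepsilon_n\to0$,*
$$\sup\{|(\mathbb P_n-P)\phi|:\phi\in\mathcal G(I_n(\rho)),\ P\phi^2\le\varepsilon_nh_n\}=o_p(h_nr_n).$$

LEMMA 5.2. (a) *We have $\|e_n\|_2=O_p(n^{-1/3})$. Under* (MV) *we have $\|e_n\|_2=O_p(r_n)$.*

(b) *We have $\sup_{I_n(2L_n)}|e_n|=o_p(h_n^{1/2})$. Under* (MV), *$e_n\to_p0$ uniformly on compact subsets of $(a,b)$.*

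(c) *Under* (MV), *for every $x$,*
$$\sup\{\|F-\widehat F_n\|_1:F\in\mathcal F_{Kn},\ l_n(F)\ge l_n(\widehat F_n)-x\}=O_p(n^{-1/2})=o_p(r_n).$$

By (b), monotonicity and the separation of the visits, the following holds with probability tending to one. The denominator $p_{\widehat F_n}$ in $\sigma_j(\widehat F_n)$ exceeds a positive constant whenever $\sigma_j\ne0$ and $T_j\in I_n(2L_n)$. Under (MV), the same is true for $T_j$ in any given compact subset of $(a,b)$. We may therefore truncate the denominators from below and apply Lemma 5.1 to the scores.

LEMMA 5.3. *Uniformly in $t\in I_n(2L_n)$,*
$$A_{\widehat F_n}(t)=A_{F_0}(t_0)+o_p(1),\qquad\mathcal K_{\widehat F_n}e_n(t)=o_p(r_n).$$

5.2. *Localizing the characterization.* Define
$$U_n(t)=\frac{\widehat F_n(t_{0n}+h_nt)-F_{0n}(t_{0n})}{h_n},\qquad\Lambda_n(t)=\frac{D_n(t_{0n}+h_nt)}{nh_n^2},$$
$$W_n(t)=\frac{(\mathbb P_n-P)\,\xi_{t_{0n},\,t_{0n}+h_nt}(\widehat F_n)}{h_nr_n}.$$
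By Lemma 2.1, $(U_n,\Lambda_n)$ is complementary with mesh $c_n$. By (2), (10) and Lemma 5.3, uniformly in $|t|\le L_n$,
$$\frac{h_n}{r_n}\{\Lambda_n(t)-\Lambda_n(0)\}=W_n(t)-\int_0^t\{A+o_p(1)\}\frac{e_n(t_{0n}+h_ns)}{r_n}\,ds+o_p(1)|t| . \tag{12}$$

We record two properties of $W_n$. First, Lemma 5.1(a) bounds the expected supremum over $|t|\le2^j\le2L_n$ by $C2^{j/2}$. Summing these bounds with weights $2^{-j}$ gives
$$\sup_{1\le\rho\le L_n}\rho^{-1}\sup_{|t|\le\rho}|W_n(t)|=O_p(1). \tag{13}$$

Second, $W_n\to_dW$ uniformly on bounded intervals. Indeed, for $[s,t)\subset I_n(\rho)$,
$$P|\xi_{s,t}(\widehat F_n)-\xi_{s,t}(F_{0n})|^2\le Ch_n\Big(\sup_{I_n(\rho)}|e_n|^2+\|e_n\|_2^2\Big)=o_p(h_n).$$
So Lemma 5.1(b) allows us to replace $\widehat F_n$ by $F_{0n}$. The same lemma gives asymptotic equicontinuity, and the finite-dimensional distributions converge by (11) and Lindeberg's theorem. Different time points give independent limits, because the probability of consecutive visits in two different windows is $O(h_n^2)$.

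We now pass to a further subsequence and use the almost sure representation theorem ([20], Theorem 1.10.4). Thus we may assume that $W_n\to W$ locally uniformly, almost surely. We may also assume that countably many given $O_p$ and $o_p$ statements hold almost surely as $O$ and $o$ statements. We do so for those above and those in the proof of Lemma 5.5, taking windows and levels rational. From here on we argue along a fixed sample path.

PROPOSITION 5.4. (a) *If $c<\infty$, then $(U_n,\Lambda_n)$ converges to the solution for $(c,W)$.*

(b) *If $c=\infty$, then each $\widehat F_{nk}$ has jumps of size $\{f_{0k}(t_0)+o(1)\}h_n$ at both ends of $I_n(1/2)$. Moreover,*
$$\widehat z_n=\{\theta(\widehat F_n)-\theta_n\}/r_n\to\widehat z=A^{-1}\{W(\tfrac12)-W(-\tfrac12)\}.$$

PROOF. Differentiability of $F_0$ at $t_0$ gives
$$h_n^{-1}e_n(t_{0n}+h_ns)=U_n(s)-\ell_{c_n}(s)+o(1)(1+|s|),\qquad|s|\le L_n .$$
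Hence $M_n(L_n)=o(L_n)$, by Lemma 5.2(b). By (12) and (13), the input of $(U_n,\Lambda_n)$ satisfies (5) with $v_n=(r_n/h_n)W_n$. Proposition 4.3 now gives (a).

If $c=\infty$, then $c_n=1$ and $v_n\to0$. So $U_n\to\ell_1$, which gives the statement about the jumps. In particular $\Lambda_n(\pm\frac12)=0$. Since $e_n$ is constant on $I_n(1/2)$, equation (12) yields
$$0=W_n(\tfrac12)-W_n(-\tfrac12)-\{A+o(1)\}\widehat z_n+o(1).\qquad\square$$

5.3. *The profile likelihood.* Define the convex function
$$Q_n(z)=2\big[l_n(\widehat F_n)-\sup\{l_n(F):F\in\mathcal F_{Kn},\ \theta(F)=\theta_n+r_nz\}\big].$$
For $c<\infty$, let $Q$ be given by (7), using the solution for $(c,W)$. For $c=\infty$, let $Q(z)=(z-\widehat z)^TA(z-\widehat z)$. The next lemma, proved in Section 6, controls the first term of (1).

LEMMA 5.5. *Let $F^{(n)}\in\mathcal F_{Kn}$, and under* (MV) *assume that $\|F^{(n)}-\widehat F_n\|_1=o(r_n)$. Put*
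$$u_n(t)=\frac{(F^{(n)}-\widehat F_n)(t_{0n}+h_nt)}{r_n},\qquad\Sigma_n=2\sum_i\kappa\Big(\frac{p_{F^{(n)}}(O_i)}{p_{\widehat F_n}(O_i)}\Big).$$

(a) *If some $|u_{nk}|$ tends to infinity uniformly on a fixed interval of positive length, then $\Sigma_n\to\infty$.*

(b) *Let $\rho>0$ be rational, and let $u_n$ be uniformly bounded on $[-\rho,\rho)$. Suppose that, for almost every $s$ in this interval, $u_n(s_n)\to u(s)$ whenever $s_n\to s$. Then*
$$\liminf\Sigma_n\ge\int_{-\rho}^\rho u^TAu\,dt.$$
*If also $F^{(n)}=\widehat F_n$ outside the $m$ windows $I_n(\rho)$, then $\Sigma_n$ converges to this integral.*

PROPOSITION 5.6. *$Q_n(z)\to Q(z)$ for every $z\in\mathbb R^d$.*

PROOF. First let $c<\infty$, so that $nh_n^3=1$. Suppose that $H_n$ is obtained from $F^{(n)}$ in the same way as $U_n$ is obtained from $\widehat F_n$. Then $u_n=H_n-U_n$, and the windows contribute $\int_{[-\rho,\rho)}\Lambda_n^TdH_n$ to the last term of (1).

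For the upper bound, take $H_n$ from Lemma 4.4(b). It determines an $F^{(n)}\in\mathcal F_{Kn}$ which equals $\widehat F_n$ outside the windows and has $\theta(F^{(n)})=\theta_n+r_nz$. By (1) and Lemma 5.5(b), $\limsup Q_n(z)\le Q(z)+\varepsilon$.

For the lower bound, pass to a subsequence attaining $\liminf Q_n(z)$. Choose $F^{(n)}$ within $o(1)$ of the supremum that defines $Q_n(z)$. By the upper bound and Lemma 5.2(c), Lemma 5.5 applies, and $\Sigma_n$ is bounded. Part (a) of that lemma and monotonicity show that the $H_n$ are uniformly bounded on bounded sets.

All terms in (1) are nonnegative. Hence Lemmas 4.4(a) and 5.5(b) give an $H$, admissible for $z$, such that
$$\liminf Q_n(z)\ge\int_{-\rho}^\rho(H-U)^TA(H-U)\,dt+2\int_{(-\rho,\rho)}\Lambda^TdH .$$
Letting $\rho\to\infty$ gives $\liminf Q_n(z)\ge Q(z)$.

Now let $c=\infty$. Every competitor has $u_n=z-\widehat z_n$ on $[-\frac12,\frac12)$. For the upper bound, change $\widehat F_n$ only on the windows $I_n(1/2)$. By Proposition 5.4(b) and $r_n=o(h_n)$, this preserves monotonicity and creates no new atoms. So the last term of (1) is zero, and Lemma 5.5(b) with $\rho=\frac12$ gives the limit $Q(z)$. The lower bound follows from Lemmas 5.2(c) and 5.5(b) as before. □

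PROOF OF THEOREM 2.3. The convex functions $Q_n$ converge pointwise to the finite function $Q$, and hence locally uniformly ([17], Theorem 10.8). Since $Q(z)\to\infty$ as $|z|\to\infty$, convexity shows that the sets $\{Q_n\le x+1\}$ eventually lie in a fixed bounded set. As $\psi$ is Lipschitz near $\theta_0$, this proves (iii).

Next, note that
$$\lambda_n=\inf\{Q_n(z):\psi(\theta_n+r_nz)=\psi(\theta_n)\}.$$
Every limit point of a bounded sequence of feasible $z$ satisfies $Bz=0$. Conversely, since $B$ has rank $q$, the implicit function theorem shows that every $z$ with $Bz=0$ is a limit of feasible points. Therefore $\lambda_n\to\min\{Q(z):Bz=0\}$. For $c=\infty$ we have $\widehat z\sim N(0,A^{-1})$, so that this minimum has the $\chi^2_q$ distribution. This proves (ii).

Along any subsequence as in (ii), the portmanteau theorem and Theorem 4.5 give
$$\limsup P(\lambda_n>x)\le P(\mathbb L_c\ge x)\le P(\chi^2_q\ge x)=P(\chi^2_q>x).$$
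Every subsequence contains one of this kind, so (i) follows.

For several samples the log likelihoods add, and we stack the processes of all samples. The only change is that the blocks of $A$ belonging to sample $s$ are multiplied by $\nu_s$, both in the drift in (12) and in the covariance of $W$. Section 4 applies to the resulting matrix. □

**6. Technical proofs.**

PROOF OF LEMMA 5.1. Uniformly bounded monotone functions have $L_2$ bracketing entropy at most $C/\gamma$ at precision $\gamma$, under any probability measure ([20], Theorem 2.7.5). Apply this to $F_k$, $F'_k$ and the indicators of half-lines, under the conditional law of each visit given $T_j\in I$. The conditioning event has probability at most $C|I|$, and the $\phi_j$ are Lipschitz. Hence
$$\log N_{[\,]}(\gamma,\mathcal G(I),L_2(P))\le C|I|^{1/2}/\gamma .$$
For $0<\varepsilon\le C$, the entropy integral up to $\varepsilon|I|^{1/2}$ is thus at most $C(\varepsilon|I|)^{1/2}$. The maximal inequality for bounded classes ([20], Lemma 3.4.2) gives
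$$E\sup\{|(\mathbb P_n-P)\phi|:\phi\in\mathcal G(I),\ P\phi^2\le\varepsilon^2|I|\}\le C\Big\{\Big(\frac{\varepsilon|I|}n\Big)^{1/2}+\frac1{\varepsilon n}\Big\}.$$
A large constant $\varepsilon$ gives (a). For (b), note that $h_nr_n=(h_n/n)^{1/2}$ and $nh_n\to\infty$. Let first $n\to\infty$ and then $\varepsilon\to0$. □

PROOF OF LEMMA 5.2. (a) Put $\bar p_F=(p_F+p_{F_{0n}})/2$. We use [19], Theorem 7.4, which is nonasymptotic. Let $\mathcal J(\gamma)$ bound the bracketing entropy integral of the functions $\bar p_F^{1/2}$ in a Hellinger ball of radius $\gamma$ around $p_{F_{0n}}$, with $\mathcal J(\gamma)/\gamma^2$ nonincreasing. The theorem gives the Hellinger rate $\gamma_n$ for the MLE, provided that $\sqrt n\gamma_n^2\ge C\mathcal J(\gamma_n)$ and $n\gamma_n^2\to\infty$.

Under (CS), $\bar p_F^{1/2}$ is a bounded monotone function of $T_1$ for each outcome. Under (MV), all outcomes have true probabilities bounded away from zero, so $\bar p_F^{1/2}$ is Lipschitz in the values $F(T_j)$. In both cases we can take $\mathcal J(\gamma)=C\gamma^{1/2}$, which gives the rate $n^{-1/3}$. Since $F_k(T_j)$ is a sum of boundedly many outcome probabilities, $\|F-F_{0n}\|_2$ is at most a constant times the Hellinger distance.

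Under (MV) with $\delta_n>0$, the restriction of $F$ to $[a,b]$ is given by $N\le C/\delta_n$ numbers. Multiply each by the square root of the length of its grid cell within $[a,b]$. A Euclidean ball of radius $\gamma$ in $\mathbb R^N$ is covered by $(C\gamma/\varepsilon)^N$ cubes of side $\varepsilon N^{-1/2}$, and each cube gives a bracket of size at most $C\varepsilon$. We can therefore take $\mathcal J(\gamma)=C\gamma\delta_n^{-1/2}$, which gives the rate $(n\delta_n)^{-1/2}$.

(b) On $I_n(3L_n)$, the function $F_{0n}$ is within $o(h_n^{1/2})$ of an affine function. Suppose that $|e_{nk}|>\varepsilon h_n^{1/2}$ at a point of $I_n(2L_n)$. By monotonicity, $|e_{nk}|>\varepsilon h_n^{1/2}/2$ on an adjacent interval with length of order $h_n^{1/2}$. Then $\|e_n\|_2^2$ is at least of order $h_n^{3/2}$. By (a), $\|e_n\|_2^2=O_p(h_n^2)$, so this event has probability tending to zero. The second statement follows in the same way, using continuity of $F_0$.

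(c) Since $\kappa(x)\ge(\sqrt x-1)^2$ and $p_{\widehat F_n}\le1$, identity (1) gives $\mathbb P_n(p_F^{1/2}-p_{\widehat F_n}^{1/2})^2\le x/n$. Hence $\mathbb P_n|p_F-p_{\widehat F_n}|\le2(x/n)^{1/2}$. By Lemma 5.1(a),
$$P|p_F-p_{\widehat F_n}|=O_p(n^{-1/2}),$$
uniformly in such $F$. The true outcome probabilities and $g$ are bounded away from zero, so the left side dominates a constant multiple of $\|F-\widehat F_n\|_1$. □

PROOF OF LEMMA 5.3. Under (CS) the lemma follows from Lemma 5.2(b), so assume (MV). The kernels
$$\bar g(t,\cdot)/|\widehat F_{nk}(t)-\widehat F_{nk}(\cdot)|,\qquad t\in I_n(2L_n),$$
are uniformly bounded with probability tending to one. They converge in $L_2$, uniformly in $t$ and in probability, to the kernel of $\mathcal K_{F_0}$ at $t_0$. This proves the first claim, and it also gives
$$\mathcal K_{\widehat F_n}e_n(t)=\mathcal K_{F_0}e_n(t_0)+o_p(r_n).$$
It remains to show that $e_n/r_n$ tends to zero weakly in $L_2[a,b]$, in probability.

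Let $I\subset(a,b)$ be a compact interval. The coefficients of $\mathcal A_{\widehat F_n}$ are bounded on $I$, and they converge in $L_2$ to those of $\mathcal A_{F_0}$. Hence, by Lemma 5.2(a),
$$\|\mathcal A_{\widehat F_n}e_n\|_{L_2(I)}=O_p(r_n),\qquad\|\mathcal A_{\widehat F_n}e_n-\mathcal A_{F_0}e_n\|_{L_1(I)}=o_p(r_n).$$
By (2), (10) and Lemma 5.1(a), uniformly in $s,t\in I$,
$$n^{-1}\{D_n(t)-D_n(s)\}=-\int_s^t\mathcal A_{\widehat F_n}e_n\,du+O_p(n^{-1/2}). \tag{14}$$

Since $\widehat F_{nk}$ is consistent and $F_{0k}$ is strictly increasing, all points of $I$ are within $o_p(1)$ of an atom of $\widehat F_{nk}$ in $I$. The function $D_{nk}$ vanishes at these atoms. So (14) and the Cauchy–Schwarz inequality give $\sup_I|D_n|/n=o_p(r_n)$. Using (14) again, we obtain
$$\sup_{s,t\in I}\Big|\int_s^t\mathcal A_{F_0}(e_n/r_n)\,du\Big|=o_p(1).$$

As $\|e_n/r_n\|_2=O_p(1)$, it now suffices to prove a deterministic statement: a bounded sequence $x_n$ in $L_2[a,b]$ tends weakly to zero if $\int_s^t\mathcal A_{F_0}x_n\to0$ for all $s,t\in(a,b)$.

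The operator $\mathcal A_{F_0}$ is bounded on $L_2[a,b]$, so any weak limit point $x$ satisfies $\mathcal A_{F_0}x=0$. Therefore
$$0=\int x^T\mathcal A_{F_0}x=\sum_k\int\frac{g_1x_k^2}{F_{0k}}+\int\frac{g_*x_+^2}{1-F_{0+}}+\frac12\sum_k\iint\bar g(t,u)\frac{\{x_k(t)-x_k(u)\}^2}{|F_{0k}(t)-F_{0k}(u)|}\,dt\,du .$$
It follows that $x(T_1)=0$ and $x(T_{j+1})=x(T_j)$ almost surely. Since $g>0$, we conclude that $x=0$. □

PROOF OF LEMMA 5.5. Fix $\rho$, which in part (a) is chosen so that $[-\rho,\rho)$ contains the given interval. Call a subject *local* if it has a visit $T_j$ in one of the windows $I_n(\rho)$ with $\sigma_j\ne0$. There are $O_p(nh_n)=O_p(r_n^{-2})$ local subjects. Of these, $O_p(nh_n^2)=o_p(r_n^{-2})$ have two such visits, and we set them aside.

For each remaining local subject, put $s_i=(T_j-t_{0n})/h_n$ and $x_i=p_{F^{(n)}}(O_i)/p_{\widehat F_n}(O_i)$. Since $p_F$ is affine in $F$, and the denominators are bounded below,
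$$x_i-1=r_n\sigma_j(\widehat F_n)^Tu_n(s_i)+O\Big(\sum_{j'=j\pm1}|F^{(n)}-\widehat F_n|(T_{j'})\Big). \tag{15}$$
Here $u_n$ is the block belonging to the relevant window, and terms for nonexistent visits are omitted. Under (CS) there is no remainder.

To bound the remainder under (MV), consider
$$\phi=\sum_j1\{T_j\in I_n(\rho)\}\sum_{j'=j\pm1}|F-\widehat F_n|(T_{j'}).$$
Since $\bar g$ is bounded, both $P\phi$ and $P\phi^2$ are at most $Ch_n\|F-\widehat F_n\|_1$. Lemma 5.1(b), with $\varepsilon_n=r_n^{1/2}$, shows that
$$\mathbb P_n\phi\le Ch_n\|F-\widehat F_n\|_1+o(h_nr_n)$$
for every sequence of functions $F$ with $\|F-\widehat F_n\|_1=O(r_n)$.

Take $F=F^{(n)}$. Then $n\mathbb P_n\phi=o(r_n^{-1})$. By Markov's inequality, the remainder in (15) is uniformly $o(r_n)$, except for $o(r_n^{-2})$ subjects. Taking $F=F_{0n}$ and using Lemma 5.2 shows similarly that $\sigma_j(\widehat F_n)=\sigma_j(F_{0n})+o(1)$, except for $o(r_n^{-2})$ subjects. We set these exceptional subjects aside as well.

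For (a), consider the remaining subjects with $s_i$ in the given interval who fail from the corresponding cause in $(T_{j-1},T_j]$. By the law of large numbers, their number is at least a positive constant times $r_n^{-2}$. For them, $|\sigma_j(\widehat F_n)^Tu_n(s_i)|\ge|u_{nk}(s_i)|$. So (15) gives $|x_i-1|/r_n\to\infty$ uniformly, and hence $\Sigma_n\to\infty$.

For (b), equation (15) and the expansion $2\kappa(x)\sim(x-1)^2$ at $x=1$ give
$$2\kappa(x_i)=r_n^2\big[\{\sigma_j(F_{0n})^Tu_n(s_i)\}^2+o(1)\big],$$
uniformly over the remaining subjects. For each window, consider the matrix-valued measure that puts mass $r_n^2\sigma_j(F_{0n})\sigma_j(F_{0n})^T$ at each $s_i$. By (11) and the law of large numbers, it converges weakly to $A_{F_0}(t_0)\,dt$ on $[-\rho,\rho)$. The remaining subjects therefore contribute $\int_{-\rho}^\rho u^TAu\,dt+o(1)$ to $\Sigma_n$. All other contributions are nonnegative, which proves the inequality.

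Finally, suppose that $F^{(n)}=\widehat F_n$ outside the windows. Then subjects that are not local contribute nothing. Each of the $o(r_n^{-2})$ subjects set aside contributes $O(r_n^2)$, because $|F^{(n)}-\widehat F_n|=O(r_n)$ everywhere. This proves convergence. □
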